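\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\smallskip}
\newcommand{\step}[2]{\par\medskip\noindent{\bf #1 step:} #2\par\noindent}

\begin{document}

\title[Macroscopic limit of a stochastic sweeping process]
{Macroscopic limit of the stochastic sweeping process of hard disks
and a derivation of the congested crowd motion model}
\author{Claude}
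\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hydrodynamic limit of Brownian hard disks in the plane, at all densities up
to close packing and for arbitrary initial configurations with bounded second moment. The
limit is a nonlinear diffusion equation governed by the thermodynamic pressure. When the
noise is then sent to zero, we obtain the macroscopic model of crowd motion with hard
congestion, which is not the limit of the noiseless disks. The main tool is an
integrability estimate for the contact forces, uniform in the number of disks.
\end{abstract}
\subjclass[2020]{60K35; 34A60; 60H10; 82C22}
\keywords{Sweeping process; hard disks; hydrodynamic limit; crowd motion; optimal transport}
\maketitle
\tableofcontents

\section{Introduction}

This paper deals with a stochastic sweeping process whose dimension tends to infinity. It
describes $N$ rigid disks which follow a velocity field, are shaken by independent Brownian
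motions and may not overlap. Two subjects meet in this problem, the modelling of congested
crowds and the theory of hydrodynamic limits. We begin with what is known on each side.

\head{Sweeping process and crowd motion}

Consider $N$ disks of diameter $\eps:=N^{-1/2}$, so that their total area does not depend
on $N$. Their centers belong to
$$Q_N:=\{q\in(\R^2)^N,\ |q_i-q_j|\ge\eps\ \text{ for } i\ne j\}.$$
Given a spontaneous velocity $U:\R^2\to\R^2$, we put ${\bf U}(q):=(U(q_1),\dots,U(q_N))$
and study
\begin{equation}\label{micro}
dq+\mathrm N(Q_N,q)\ni{\bf U}(q)\,dt+\sqrt{2\vartheta}\,dB_t ,
\end{equation}
where $\mathrm N$ is the proximal normal cone and $B$ is a Brownian motion in $\R^{2N}$.
For $\vartheta=0$ this is the crowd motion model of B.~Maury and J.~Venel \cite{MV}, a
perturbed sweeping process in the sense of J.J.~Moreau \cite{Moreau}. Brownian hard balls
were constructed by Y.~Saisho and H.~Tanaka \cite{ST,Saisho}. In \cite{BV}, F.~Bernicot and
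J.~Venel proved the well-posedness of stochastic sweeping processes by moving prox-regular
sets and proposed a noisy version of the crowd model; see \cite{GKV} for recent extensions.
These works concern a fixed $N$, and the geometric constants on which they rest degenerate
as $N\to\infty$.

A macroscopic model was introduced by B.~Maury, A.~Roudneff-Chupin and F.~Santambrogio
\cite{MRS}. It couples a density $\rho$ and a pressure $\Pi$ through
\begin{equation}\label{macro}
\partial_t\rho+\dv(\rho U)=\Delta\Pi
\end{equation}
and the congestion law
\begin{equation}\label{cong}
\rho\le\rho_*,\qquad \Pi\ge0,\qquad \Pi\,(\rho_*-\rho)=0 .
\end{equation}
The two models are compared in \cite{MRSV}, where it is explained that the second one
cannot be expected to be a limit of \eqref{micro} with $\vartheta=0$. For instance, if $U$
is horizontal and the disks start on horizontal lines $2\eps$ apart, they stay on these
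lines and the crowd saturates at a density fixed by the initial arrangement. The limit does
hold in dimension one, as proved by I.~Kim, A.~Mellet and J.S.-H.~Wu \cite{KMW}. It is
natural to ask whether noise restores it in the plane.

\head{Hydrodynamic limits}

For $\vartheta>0$, one expects \eqref{macro} with
\begin{equation}\label{state}
\Pi=\vartheta P(\rho),
\end{equation}
where $P$ is the equilibrium pressure. For hard rods on the line this is a theorem of
H.~Rost \cite{Rost}, completed by large deviation results in \cite{GNP}; there a change of
variables removes the constraint. In higher dimension, M.~Bruna and S.J.~Chapman \cite{BC}
obtained the first correction at low density by formal asymptotics. For smooth repulsive
potentials, S.R.S.~Varadhan \cite{Var} proved the limit in dimension one by the entropy
method of \cite{GPV}, and K.~Uchiyama \cite{Uch} obtained a conditional result in higher
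dimension.

Hard disks at high density raise two difficulties of their own. First, the contact forces
are local times, which no energy controls. A negligible fraction of the disks, arranged in
chains and arches, could carry a positive fraction of the stress. Second, disks can jam,
even at low density \cite{Kahle}. The dynamics in a box is therefore not ergodic, and a
state without dissipation has no obvious reason to be a Gibbs state.

\head{Framework and main results}

Let $\rho_*:=2/\sqrt3$ be the number density of the closest packing of disks of diameter
one, and let $P:[0,\rho_*)\to[0,\infty)$ be the pressure of such disks (Lemma
\ref{lem:P}). We fix $T>0$, write $\mu^N_t:=\frac1N\sum_i\delta_{q_i(t)}$ and denote by
$d$ the bounded Lipschitz distance. Our only assumptions are the following.
\begin{itemize}
\item[(A1)] The field $U$ is bounded and Lipschitz.
\item[(A2)] The initial configurations $q(0)\in Q_N$ are deterministic,
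$\frac1N\sum_i|q_i(0)|^2$ is bounded, and $\mu^N_0$ converges weakly to some $\rho_0$.
\end{itemize}

\begin{df}
A solution of \eqref{macro} is a pair $(\rho,\Pi)$, where $(\rho_t)_{t\in[0,T]}$ is a
weakly continuous family of probability densities starting from $\rho_0$, with
$\rho_t\le\rho_*$ and bounded second moments, $\Pi\in L^1([0,T]\times\R^2)$, and
\eqref{macro} holds in the sense of distributions.
\end{df}

\begin{thm}\label{thm:1}
Assume {\rm(A1)}, {\rm(A2)} and let $\vartheta\in(0,1]$. Then \eqref{macro} has a unique
solution $(\rho^\vartheta,\Pi^\vartheta)$ such that $\rho^\vartheta<\rho_*$ and
\eqref{state} hold almost everywhere, and the solution of \eqref{micro} satisfies
$$\lim_{N\to\infty}\E\Big[\sup_{t\le T}d(\mu^N_t,\rho^\vartheta_t)\Big]=0 .$$
\end{thm}

No smallness of the density, no absence of phase transition and no local equilibrium at
time zero is required. The initial configurations may be close packed, or may contain
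arches.

\begin{thm}\label{thm:2}
Assume {\rm(A1)} and {\rm(A2)}. Then \eqref{macro} has a unique solution $(\rho,\Pi)$
satisfying \eqref{cong} almost everywhere, and the solution of \eqref{micro} satisfies
$$\lim_{\vartheta\to0}\ \lim_{N\to\infty}\E\Big[\sup_{t\le T}d(\mu^N_t,\rho_t)\Big]=0 .$$
\end{thm}

Section \ref{sec:prel} contains preliminaries. In Section \ref{sec:forces} we solve the
first difficulty. We test the balance of forces with a Brenier map, an idea taken from
D.~Serre's compensated integrability \cite{Serre}. Here the map depends on the
configuration, and it is combined with a quantitative form of the fact that a compressed
chain of disks buckles. In Section \ref{sec:local} we use this estimate to unjam the disks
and to identify the stress. Theorem \ref{thm:1} is proved in Section \ref{sec:conv},
following the general scheme of \cite{GPV,Var}. Section \ref{sec:crowd} is devoted to
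Theorem \ref{thm:2}.

\section{Preliminaries about hard disks}\label{sec:prel}

We write $X\lesssim Y$ for $X\le CY$, $B_R$ for the open disk of radius $R$ centered at
$0$, $\|m\|$ for the total variation of a measure, and $A[n]:=n\cdot An$ for a matrix $A$.
We fix the cutoff $\phi(t):=\min(1,(2-t)_+)$ and a smooth, radially nonincreasing
probability density $\chi$ supported in $B_1$, and we put
$\chi_\ell:=\ell^{-2}\chi(\cdot/\ell)$.

For a bounded set $\Lambda\subset\R^2$ and $\zeta>0$, let
$$Z_\Lambda(\zeta):=\sum_{n\ge0}\frac{\zeta^n}{n!}\,
\big|\{x\in\Lambda^n,\ |x_i-x_j|>1\text{ for }i\ne j\}\big| .$$
The limit $p(\lambda):=\lim|\Lambda|^{-1}\log Z_\Lambda(e^\lambda)$ exists along the
dilates of any parallelogram and does not depend on it \cite[Chapter 3]{Ruelle}. The same
limit is obtained, uniformly, with any boundary condition outside $\Lambda$, since such a
condition only acts within distance one of $\partial\Lambda$. The next lemma is classical
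(see \cite{Gin} for the variance bound).

\begin{lem}\label{lem:P}
The function $p$ is increasing and strictly convex, and $\partial p(\R)=(0,\rho_*)$. Hence
the relations $P(0):=0$ and $P(\rho):=p(\lambda)$ for $\rho\in\partial p(\lambda)$ define a
continuous nondecreasing function on $[0,\rho_*)$, which tends to infinity at $\rho_*$.
\end{lem}

\begin{proof}
The second derivative of $\log Z_\Lambda(e^\lambda)$ is the variance of the number of
points. Put in $\Lambda$ a number $c|\Lambda|$ of squares of side $3$, at mutual distances
larger than $1$. Given the points outside them, the numbers of points in these squares are
independent, and equal $0$ and $1$ with probabilities at least $e^{-9\zeta}$ and
$\zeta e^{-9\zeta}$. So the variance is at least $c(\zeta)|\Lambda|$, locally uniformly in
$\zeta$, and $p$ is strictly convex. Clearly $0\le p\le e^\lambda$. Thue's packing theorem
gives $p(\lambda)\le\rho_*\lambda+1$ for $\lambda\ge0$. Small perturbations of a
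triangular lattice give $p(\lambda)\ge\rho\lambda-C_\rho$ for each $\rho<\rho_*$.
\end{proof}

From now on we use the microscopic variable $x=q/\eps$, with $N\ge3$. We set
$$g_{ij}:=|x_i-x_j|-1,\qquad n_{ij}:=\frac{x_i-x_j}{|x_i-x_j|},\qquad
\Omega:=\{x,\ g_{ij}>0\text{ for }i\neq j\},$$
and call $g_{ij}$ a gap. We also put
$$r_{ij}:=\min\big(1,\min_{k\ne i,j}g_{ik}\big),\qquad s_i:=\max_{j\ne i}r_{ij}.$$
Thus $s_i$ is the second smallest gap of the disk $i$, truncated at $1$.

Let $f$ be a probability density on $\Omega$, with expectation $\E$, such that
$$M_2(f):=N^{-2}\,\E|x|^2\qquad\text{and}\qquad
I(f):=4\int_\Omega|\nabla\sqrt f|^2=\int_\Omega\frac{|\nabla f|^2}{f}$$
are finite. The set $\Omega$ is locally Lipschitz, because $x\cdot\nabla g_{ij}>0$ for all
pairs, and $f\in W^{1,1}(\Omega)$. So the extension of $f$ by zero has distributional
derivatives
\begin{equation}\label{Df}
D_if=\nabla_if\,dx+\sum_{j\ne i}n_{ij}\,m_{ij}.
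\end{equation}
The \emph{contact measure} $m_{ij}=m_{ji}\ge0$ is a constant multiple of the trace of $f$
times the surface measure on $\{g_{ij}=0\}$. It is carried by configurations with no other
contact. For almost every position of the other disks, the slice $x_i\mapsto f(x)$ has
bounded variation, and its derivative is obtained by disintegrating \eqref{Df}. For a
bounded Lipschitz field $V=(V_1,\dots,V_N)$,
\begin{equation}\label{ibp}
\sum_{i<j}\int(V_i-V_j)\cdot n_{ij}\,dm_{ij}+\E[\dv V]=-\int_\Omega V\cdot\nabla f .
\end{equation}
Indeed this is \eqref{Df} when $V$ has compact support. The choice $V=\phi(|x|/R)x$, with
$R\to\infty$, gives
\begin{equation}\label{mass}
\sum_{i<j}\|m_{ij}\|\le N\sqrt{M_2(f)I(f)},
\end{equation}
and the general case follows by truncation. The densities produced by \eqref{micro} will
satisfy
\begin{equation}\label{H}\tag{H}
M_2(f)+I(f)\le C_0,\qquad C_0\text{ independent of }N .
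\end{equation}

We end this section with bounds for the entropy $h(f):=\frac1N\int f\log f+\log N$. They
will allow us to start from arbitrary configurations.

\begin{lem}\label{lem:ent}
If $f$ is invariant under permutations of the disks and $h(f)$ is finite, then
$$-C-M_2(f)\le h(f)\le C+\log\big(1+(1+M_2(f))I(f)\big),$$
with an absolute constant $C$.
\end{lem}

\begin{proof}
The lower bound follows by comparison with a Gaussian density. For a probability density
$F$ on $\R^n$, the inequalities of Jensen and Gagliardo give
$$\int F\log F\le n\log\|F\|_{n/(n-1)}\le n\log\Big(\frac1n\sum_{k=1}^n\|D_kF\|\Big).$$
Let $Y_i:=x_i+\xi_i$, the $\xi_i$ being independent with density $\chi_{1/4}$, and let
$F_Y$ be the conditional density of $x$ given $Y$. Then $\E\|D_iF_Y\|\le\|D_if\|+C$. The
difference $\E\int F_Y\log F_Y-\int f\log f$ is the mutual information of $x$ and $Y$. It
is at least $\log N!$: given the unlabelled configuration, the labelling is uniform and $Y$
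determines it. Hence
$$\int f\log f+\log N!\le2N\log\Big(C+\frac CN\sum_i\|D_if\|\Big),$$
and we conclude by \eqref{Df} and \eqref{mass}.
\end{proof}

\section{Integrability results for the contact forces}\label{sec:forces}

Under \eqref{H}, the bound \eqref{mass} controls the forces in $L^1$. We will see in Lemma
\ref{lem:repl} that the stress at the disk $i$ can be represented by a function of size
$1/s_i$. The following theorem therefore excludes its concentration.

\begin{thm}\label{thm:int}
Under \eqref{H}, there is a constant $C$, depending only on $C_0$, such that
$$\E\,\#\{(i,j),\ g_{ij}\le\delta\}\le C\delta N\quad(0<\delta\le1)
\qquad\text{and}\qquad \E\sum_is_i^{-7/6}\le CN .$$
\end{thm}

\subsection{Large clusters of nearly touching disks}

In this subsection $\kappa\in(0,1)$ is a small absolute constant, to be fixed below.
Implicit constants are absolute and do not depend on $\kappa$. For $0<\delta\le1/200$ we
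put
\begin{equation}\label{ai}
K:=\frac{16}\kappa\log\frac1\delta,\qquad
a_i:=\sum_{j\ne i}\phi\Big(\frac{|x_j-x_i|}K\Big)\,\phi\Big(\frac{s_j}\delta\Big).
\end{equation}
So $a_i$ counts the disks near $x_i$ which have two small gaps.

\begin{prop}\label{prop:cluster}
If $M_2(f)$ and $I(f)$ are finite, then
$$\E\,\#\{i,\ a_i\ge K/8\}\lesssim K^4\delta^{3/2}N\,(1+I(f)).$$
\end{prop}

The proof uses two lemmas. The first one provides an expanding field adapted to a given
set of points.

\begin{lem}\label{lem:field}
Let $n\ge1$. There is a field $v(y)=v(y;y_1,\dots,y_n)\in\R^2$, defined for
$y,y_1,\dots,y_n\in\R^2$, such that $v$ and $A:=\nabla_yv$ are jointly continuous and
\begin{enumerate}
\item[(a)] $|v|+|A|\lesssim\sqrt n$;
\item[(b)] $A$ is symmetric, and $0\le A(y)\le e^{|y-y'|/K}A(y')$ as quadratic forms;
\item[(c)] $\sqrt{\det A(y)}\gtrsim1/K$ if $|y-y_i|\le2K$ for some $i$;
\item[(d)] for each $i$, the map $y_i\mapsto v(y_i;y_1,\dots,y_n)$ is monotone.
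\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta(y):=(2\pi K^2)^{-1}e^{-|y|/K}$ and $\sigma:=\sum_i\eta(\cdot-y_i)$. We use the
theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Villani}. There is a unique
gradient $\nabla\Psi$ of a convex function which transports $\sigma$ to the Lebesgue
measure on the centered disk of area $n$. It maximizes the correlation among all couplings
of these measures, and the absolutely continuous part of $D^2\Psi$ has determinant $\sigma$
almost everywhere.

We set $v:=\eta*\nabla\Psi$, so that $A=\nabla\eta*\nabla\Psi=\eta*D^2\Psi$. Then (a) and
(b) are clear. Compactness of Lipschitz convex functions and uniqueness show that
$\nabla\Psi\in L^1_{loc}$ depends continuously on $(y_i)$, whence the joint continuity. As
$\sqrt{\det}$ is concave and nondecreasing on nonnegative matrices,
$\sqrt{\det A}\ge\eta*\sqrt\sigma$, which gives (c). Finally let $\Psi',v'$ correspond to
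other points $y'_i$. Optimality yields
$$\sum_i\int(y_i+\xi)\cdot\big[\nabla\Psi(y_i+\xi)-\nabla\Psi'(y'_i+\xi)\big]\eta(\xi)\,d\xi\ge0 .$$
Exchanging the two families and adding, we get
$\sum_i(y_i-y'_i)\cdot(v(y_i)-v'(y'_i))\ge0$, which contains (d).
\end{proof}

The second lemma concerns one disk, with center $y$, among fixed disks with centers $x_k$
at mutual distances at least $1$. We write $g_k:=|y-x_k|-1$ and $n_k:=\nabla g_k$, and we
denote by $\mathcal W$ the set where at least two of the $g_k$ belong to $[0,2\delta]$.

\begin{lem}\label{lem:cage}
There is an absolute constant $\kappa_0>0$ with the following property. Let
$F\in BV(\R^2)$ be nonnegative and vanish where some $g_k<0$. Assume that
$DF=\nabla F\,dy+\sum_kn_km_k$, with $m_k\ge0$ carried by $\{g_k=0\}$, and that for some
$G\geq 0$ and all unit vectors $e$,
\begin{equation}\label{hypF}
|e\cdot\nabla F|\le G+\frac{\kappa_0}\delta F\sum_k\one_{g_k\le2\delta}\,|e\cdot n_k| .
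\end{equation}
Let $A$ be a continuous field of nonnegative symmetric matrices with $A(y)\le2A(y')$ for
$|y-y'|\le1$. Then
$$\frac1\delta\sum_k\int_{g_k\le2\delta}FA[n_k]+\delta^{-3/4}\int_{\mathcal W}F\sqrt{\det A}
\lesssim\sum_k\int A[n_k]\,dm_k+\int(F+G)\tr A .$$
\end{lem}

\begin{proof}
By a partition of unity, which replaces $G$ by $C(F+G)$ on each piece, we may assume that
$F$ is supported in a disk of center $y_0$ and radius $1/100$. We may then take $A$
constant. Put $\beta:=\tr A$ and $\mathcal B:=\sum_k\int A[n_k]\,dm_k$.

\step{First}{Choice of coordinates.}
Only the indices with $0.99\le|y_0-x_k|\le1.02$ matter. The corresponding vectors
$n_k(y_0)$ make mutual angles larger than $55^\circ$, so there are at most six of them. Fix
an eigenline of $A$ for its smallest eigenvalue, and call $k$ longitudinal if $n_k(y_0)$ is
within $20^\circ$ of this line. There are at most two longitudinal indices, and the others
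satisfy $A[n_k]\gtrsim\beta$ on the support of $F$. We choose orthonormal coordinates such
that the longitudinal centers lie on the axis $\{y_2=0\}$, and put $\alpha:=A[e_1]$. Then
$\det A\le\alpha\beta$. For a unit vector $n$ and a suitable sign,
$|n\pm e_1|^2\le2n_2^2$, so that $\alpha\le2A[n]+4\beta n_2^2$. Hence
\begin{equation}\label{norm}
\tfrac12A[n]\le\alpha|n_1|+\beta|n_2|\le2A[n]+5\beta|n_2| .
\end{equation}

\step{Second}{Buckling.}
For a smooth odd nondecreasing function $\sigma$ with $|\sigma|\le1$, we have
$\int\sigma(y_2)\,D_2F\le0$. If $k$ is longitudinal, the second coordinate $n_{k,2}$ has
the sign of $y_2$. Letting $\sigma$ tend to the sign function, we obtain
$$\sum_{k\text{ longitudinal}}\int|n_{k,2}|\,dm_k\le\int|\partial_2F|+\sum_{\text{other }k}\|m_k\| .$$
With \eqref{norm}, this gives
\begin{equation}\label{T}
\mathcal T:=\alpha\|D_1F\|+\beta\|D_2F\|\lesssim\mathcal B+\alpha\int|\partial_1F|+\beta\int|\partial_2F| .
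\end{equation}

\step{Third}{Conclusion.}
On a line parallel to $e_r$ ($r=1,2$), the essential supremum of $F$ is at most its
variation. Moreover $g_k$ is convex, so the integral of $|n_{k,r}|=|\partial_rg_k|$ over the
part of the line where $0\le g_k\le2\delta$ is at most $4\delta$. Therefore
\begin{equation}\label{trace}
\frac1\delta\int_{g_k\le2\delta}F\,|n_{k,r}|\le4\|D_rF\| .
\end{equation}
Inserting \eqref{hypF} and \eqref{trace} in \eqref{T}, we find
$\mathcal T\lesssim\mathcal B+\beta\int G+\kappa_0\mathcal T$. The last term is absorbed if
$\kappa_0$ is small. It remains to bound the left side of the lemma by $C\mathcal T$. For
the first term this follows from \eqref{norm} and \eqref{trace}.

For the second term we note that $|\mathcal W\cap\operatorname{supp}F|\lesssim\delta^{3/2}$.
Indeed, on the intersection of two annuli $\{0\le g_k\le2\delta\}$, the coordinate along the
line of the centers and the square of the other coordinate both vary in intervals of length
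$O(\delta)$. Since $\|F\|_2^2\le\|D_1F\|\,\|D_2F\|$, we get
$$\int_{\mathcal W}F\sqrt{\det A}\lesssim\delta^{3/4}\sqrt{\alpha\beta}\,\|F\|_2\le\delta^{3/4}\mathcal T .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
We would like to expand the plane around the disks with large $a_i$. This set of disks is a
discontinuous function of $x$, so we replace it by a random set whose law varies slowly.

\step{First}{Random marking.}
Fix $J\subset\{1,\dots,N\}$. For $i\in J$, let $d_i$ be the distance from $x_i$ to the other
centers with index in $J$, and
$$b_i:=a_i\Big(1-\phi\Big(\frac{d_i}{6K}\Big)\Big),\qquad
\pi_i:=\min\Big(\frac12,\delta^2e^{\kappa b_i}\Big).$$
If each $i\in J$ is marked independently with probability $\pi_i$, the marked set is
$M\subset J$ with probability
$$w_M(x):=\prod_{i\in M}\pi_i\prod_{i\in J\setminus M}(1-\pi_i).$$
This is a Lipschitz function of the mutual distances, and
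$|\partial\log w_M/\partial b_i|\le\kappa$. Only the indices with $d_i\ge6K$ contribute to
its derivatives. The disks of radius $2K+2$ around the corresponding centers are disjoint
and contain no other center with index in $J$. So for $j\notin J$ and $|e|=1$,
\begin{equation}\label{gradw}
|e\cdot\nabla_j\log w_M|\lesssim\kappa\Big(1+\frac1\delta\sum_k\one_{g_{jk}\le2\delta}|e\cdot n_{jk}|\Big).
\end{equation}

Fix $M\neq\emptyset$. Let $v$ and $A$ be given by Lemma \ref{lem:field} for the points
$(x_i)_{i\in M}$, and put $V_k:=v(x_k)$, $A_k:=A(x_k)$. By (b), the quantity
$V\cdot\nabla|x_j-x_k|=(V_j-V_k)\cdot n_{jk}$ is nonnegative, and it is comparable to
$|x_j-x_k|A_j[n_{jk}]$ when $|x_j-x_k|\le12K$. The cutoffs at scale $K$ have derivatives
$O(1/K)$, and $\tr A$ varies by a bounded factor at this scale. Consequently
\begin{equation}\label{Vw}
|V\cdot\nabla\log w_M|\lesssim\kappa\sum_{j\notin J}
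\Big(\tr A_j+\frac1\delta\sum_k\one_{g_{jk}\le2\delta}A_j[n_{jk}]\Big).
\end{equation}

\step{Second}{Balance of forces for a fixed marked set.}
Let $F:=w_Mf$ and consider the finite quantities
\begin{gather*}
\mathcal B:=\sum_{j\notin J}\Big(\sum_k\int A_j[n_{jk}]\,w_M\,dm_{jk}+\int F\tr A_j\Big),\\
\mathcal D:=\frac1\delta\sum_{j\notin J}\sum_k\int_{g_{jk}\le2\delta}FA_j[n_{jk}],\qquad
\mathcal R:=\sqrt{N|M|}\int w_M|\nabla f| .
\end{gather*}
For $k\notin J$, the field $v$ does not depend on $x_k$, so
$\int V_k\cdot D_kF=-\int F\tr A_k$. For $k\in J$, the function $V_k$ is bounded, continuous
and monotone in $x_k$, by (d) if $k\in M$ and by (b) otherwise. Mollifying it, we see that
$\int V_k\cdot D_kF\le0$. We sum over $k$ and use \eqref{Df}, (a) and \eqref{Vw}:
\begin{equation}\label{B1}
\mathcal B\lesssim-\int_\Omega V\cdot\nabla F\lesssim\mathcal R+\kappa(\mathcal B+\mathcal D).
\end{equation}
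Next, for $j\notin J$, we apply Lemma \ref{lem:cage} to the slices of $F$ in the variable
$x_j$, along which the field $A(\cdot)$ is fixed. By \eqref{gradw}, the assumption
\eqref{hypF} holds with $G=w_M|\nabla_jf|+F$ if $\kappa$ is small. Integrating and summing
over $j$, we get with (a)
\begin{equation}\label{B2}
\mathcal D+\delta^{-3/4}\sum_{j\notin J}\int_{s_j\le2\delta}F\sqrt{\det A_j}\lesssim\mathcal B+\mathcal R .
\end{equation}
We now fix $\kappa$ so small that \eqref{B1} and \eqref{B2} give
$\mathcal B\lesssim\mathcal R$. To each $i\in M$ with $b_i>0$ corresponds an index
$j\notin J$ with $|x_j-x_i|\le2K$ and $s_j\le2\delta$, and these indices are distinct. So
(c) and \eqref{B2} yield
\begin{equation}\label{B3}
\E\big[w_M\,\#\{i\in M,\ b_i>0\}\big]\lesssim K\delta^{3/4}\sqrt{N|M|}\int w_M|\nabla f| .
\end{equation}

\step{Third}{Averaging over $M$ and $J$.}
Let $\mathcal N:=\E\sum_{i\in J}\pi_i=\E\sum_M|M|w_M$. Recall that $\pi_i=\delta^2$ when
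$b_i=0$. Summing \eqref{B3} over $M$ and using the Cauchy--Schwarz inequality, we obtain
$$\mathcal N-\delta^2N\lesssim K\delta^{3/4}\sqrt{N\,\mathcal N\,I(f)},\qquad\text{hence}\qquad
\mathcal N\lesssim K^2\delta^{3/2}N(1+I(f)).$$
Finally we put each index in $J$ independently with probability $K^{-2}$. There are $O(K^2)$
centers within distance $12K$ of $x_i$, so the event $\{i\in J,\ d_i\ge12K\}$ has
probability at least $cK^{-2}$. On this event $b_i=a_i$, and $\pi_i=1/2$ as soon as
$a_i\ge K/8$. This proves the proposition.
\end{proof}

\subsection{Small clusters and representation of the stress}

\begin{proof}[Proof of Theorem \ref{thm:int}]
We may assume that $\delta$ is small. The first estimate follows from \eqref{mass} and
Lemma \ref{lem:cage}, applied to the slices of $f$ with $A=\Id$ and $G=|\nabla_if|$.

Let $\delta':=\delta^{4/5}\geq2\delta$, and let $K$ and $a_i$ be defined by \eqref{ai} with
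$\delta'$ in place of $\delta$. Fix $i\ne j$. We dilate the cluster of the disks $i,j$ while
keeping these two fixed. For $k\ne i,j$, let $\gamma_k$ be the minimum, over all chains of
disks joining $\{i,j\}$ to $k$, of the largest gap along the chain. We set $W_i=W_j=0$,
$$W_k:=\phi\Big(\frac{2\gamma_k}{\delta'}\Big)\Big(x_k-\frac{x_i+x_j}2\Big),\qquad
V:=\phi\Big(\frac{g_{ij}}\delta\Big)\phi\Big(\frac{8a_i}K\Big)\min\Big(1,\frac{r_{ij}}\delta\Big)W .$$
The field $V$ vanishes unless $g_{ij}\le2\delta$ and $a_i\le K/4$, which we now assume.

If $W_k\ne0$, then $|x_k-x_i|\le K$. Otherwise a self-avoiding chain with gaps at most
$\delta'$ would go from $x_i$ to a distance larger than $K$, and its first interior disks
would give $a_i\ge\lfloor K/2\rfloor$. So $W$ has $O(K^2)$ nonzero components, each of size
at most $2K$. We also have $|\nabla_k\gamma_k|\le1$ and $|\nabla_ka_i|\lesssim1/\delta'$ for
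$k\ne i,j$.

At a contact between $k,l\notin\{i,j\}$ we have $\gamma_k=\gamma_l$, hence
$(W_k-W_l)\cdot n_{kl}\ge0$. If $l\in\{i,j\}$, $k\notin\{i,j\}$ and $g_{kl}\le\delta$, then
$W_k\cdot n_{kl}\ge1-\frac12|x_i-x_j|\ge\frac14$. Thus all the contact terms in \eqref{ibp}
are nonnegative, and $W\cdot\nabla r_{ij}\ge\frac14$ where $r_{ij}<\delta$. It follows that
$\E[\dv V]\le\sum_k\int|V_k||\nabla_kf|$ and
$$\dv V\ge\frac1{4\delta}\one_{\{g_{ij}\le\delta,\ r_{ij}<\delta,\ a_i\le K/8\}}
-\frac{CK^3}{\delta'}\one_{g_{ij}\le2\delta}.$$
We sum over $(i,j)$. Each disk is moved by $O(K^2)$ pairs, so the first estimate and the
Cauchy--Schwarz inequality give
$$\frac1\delta\,\E\,\#\{i,\ s_i<\delta,\ a_i\le K/8\}\lesssim\frac{K^3}{\delta'}\delta N+K^3\sqrt{\delta N I(f)} .$$
With Proposition \ref{prop:cluster} at the level $\delta'$, we obtain
$$\E\,\#\{i,\ s_i<\delta\}\lesssim K^4\big(\delta^2/\delta'+\delta'^{3/2}\big)N
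\lesssim\delta^{6/5}\log^4(1/\delta)\,N .$$
Since $6/5>7/6$, the theorem follows.
\end{proof}

We can now replace the contact measures by functions. Let
$\theta_{ij}:=(1-g_{ij}/r_{ij})_+$ and define the \emph{stress} at the disk $i$ by
\begin{equation}\label{S}
S_i:=\Id-\frac12\sum_{j\ne i}\dv_{x_i}(\theta_{ij}n_{ij})\;n_{ij}\otimes n_{ij}.
\end{equation}
If $\theta_{ij}>0$, then $j$ is the nearest neighbour of $i$ and $r_{ij}=s_i$. So
$|S_i|\lesssim1/s_i$, and $S_i$ only depends on the relative positions of the centers within
distance $2$ of $x_i$.

\begin{lem}\label{lem:repl}
Assume \eqref{H}. Let $v(y,x)\in\R^2$ be smooth on $\R^2\times\overline\Omega$ and bounded
with its derivatives. Put
$[v]:=\sup_{y,x,i}\big(|\nabla_y^2v|+|\nabla_{x_i}v|+|\nabla_{x_i}\nabla_yv|\big)$. Then
$$\Big|\sum_i\int v(x_i,x)\cdot\nabla_if+\E\sum_iS_i:\nabla_yv(x_i,x)\Big|
\lesssim N[v]+\sqrt N\,\|\nabla_yv\|_\infty .$$
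\end{lem}

\begin{proof}
We use \eqref{ibp} with $V_i=v(x_i,x)$. Then $\dv V=\sum_i\tr\nabla_yv(x_i,x)+O(N[v])$, and
the contact term is $\frac12\sum_{i\ne j}\int e_{ij}\,dm_{ij}$, where
$$e_{ij}:=\int_0^1\nabla_yv(x_j+t(x_i-x_j),x)[n_{ij}]\,dt .$$
Now apply \eqref{ibp} to the field whose only component, of index $i$, is
$\min(1,r_{ij}/\eta)\,\theta_{ij}e_{ij}n_{ij}$. It is Lipschitz and vanishes at the contacts
of $i$ with disks other than $j$. As $1/s_i$ is integrable, we can let $\eta\to0$ and get
$$\int e_{ij}\,dm_{ij}=-\E\big[\dv_{x_i}(\theta_{ij}e_{ij}n_{ij})\big]-\int\theta_{ij}e_{ij}\,n_{ij}\cdot\nabla_if .$$
Where $\theta_{ij}>0$, we have $e_{ij}=\nabla_yv(x_i,x)[n_{ij}]+O([v])$ and
$n_{ij}\cdot\nabla_ie_{ij}=O([v])$. We conclude by summing, with Theorem \ref{thm:int}.
\end{proof}

\section{Local equilibrium and identification of the pressure}\label{sec:local}

In this section $f^N$ is a sequence of densities satisfying \eqref{H}, and
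$\mu^N:=\frac1N\sum_i\delta_{\eps x_i}$. Our aim is the following static result.

\begin{thm}\label{thm:static}
Assume that $\mu^N$ converges in law to a random probability density $\rho$. Then almost
surely $\rho<\rho_*$ almost everywhere, and $\E\int P(\rho)<\infty$. For every
$w\in C^\infty_c(\R^2,\R^2)$, and for $\psi\in C_c^\infty(\R^2)$ or $\psi=1$,
$$-\eps\sum_i\int\langle\mu^N,\psi\rangle\,w(\eps x_i)\cdot\nabla_if^N
\xrightarrow[N\to\infty]{}\E\Big[\langle\rho,\psi\rangle\int P(\rho)\dv w\Big].$$
\end{thm}

\subsection{Local limits are mixtures of Gibbs states}

Let $\mathcal X$ be the space of subsets of $\R^2$ whose points are at mutual distances at
least $1$. It is compact for the vague topology. For $\omega\in\mathcal X$, let
$\mathcal O(\omega):=\{y,\ \operatorname{dist}(y,\omega)>1\}$ be the set where a new center
can be inserted. Let $u$ be independent of $x$, with standard Gaussian density $\gamma$ on
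$\R^2$, and let $\omega^N:=\{x_i-u/\eps\}_i$. It suffices to prove Theorem \ref{thm:static}
along subsequences, so we assume that
$$(\mu^N,u,\omega^N)\longrightarrow(\rho,u,\omega)\quad\text{in law.}$$

The law $\nu$ of $\omega$ is translation invariant, since a shift of $u$ by $O(\eps)$ is
negligible in total variation. Given $x$, the point $x_i-u/\eps$ has a density bounded by
$1/N$. So Theorem \ref{thm:int} and Fatou's lemma show that $\omega$ has almost surely no
contact and that, with obvious notation,
\begin{equation}\label{snu}
\E\sum_{z\in\omega\cap B_R}s(z,\omega)^{-7/6}\lesssim R^2 .
\end{equation}
For $\ell\ge1$ we put
$$\varrho^\ell(\omega):=\sum_{z\in\omega}\chi_\ell(z),\qquad
S^\ell(\omega):=\sum_{z\in\omega}\chi_\ell(z)S(z,\omega),\qquad
\alpha^\ell(\omega):=\int_{\mathcal O(\omega)}\chi_\ell .$$
By Jensen's inequality, $S^\ell(\omega^N)$ and $S^\ell(\omega)$ are bounded in $L^{7/6}$. By
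the ergodic theorem, these three functions of $\omega$ converge almost surely and in
$L^{8/7}$ as $\ell\to\infty$. Their limits $\varrho$, $\bar S$ and $\alpha$ are invariant
under translations, and under modifications of finitely many points.

\begin{prop}\label{prop:gibbs}
The law $\nu$ is a mixture of Gibbs measures of hard disks with finite activities. Almost
surely, $\varrho<\rho_*$ and $\bar S=P(\varrho)\Id$.
\end{prop}

The next lemma rules out jamming. Slow deformations of hard disks are familiar from
Mermin--Wagner arguments \cite{Rich}. Here they are made possible by the exponent $7/6>1$
in \eqref{snu}.

\begin{lem}\label{lem:unjam}
Almost surely, for every integer $r\ge10$, there is a continuous motion of finitely many
points of $\omega$, without contact, which brings each $z\in\omega\cap B_r$ to $3z$ and all
the other points outside $B_{3r}$. The motion of the latter can be kept unchanged if
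$\omega$ is replaced by any configuration without contact which agrees with it outside
$B_r$.
\end{lem}

\begin{proof}
Let $\delta$ be small and $R:=\lceil32r/\delta\rceil$. Among the $R$ annuli
$\{k\le|y|<k+1\}$, $R\le k<2R$, call clean those which are at distance more than $5$ from
all the points with $s(z,\omega)\le\delta$. By \eqref{snu}, the expected number of the other
annuli is $O(R^2\delta^{7/6})$. So at least $R/2$ annuli are clean, except with probability
$O(r\delta^{1/6})$. Almost surely this happens for some small $\delta$, which we fix.

Consider a point within distance $4$ of a clean annulus and having a gap smaller than
$\delta/4$. All its other gaps exceed $\delta$. We move all such points simultaneously by
$\delta/4$, straight away from their nearest neighbours. No contact occurs. Afterwards, all
the gaps of the points within distance $3$ of a clean annulus are at least $\delta/4$.

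Let $b$ be the continuous function with $b(s)=2s$ on $[0,r]$, with slope $-\delta/8$ on the
radii of the clean annuli until it reaches zero, and with slope $0$ elsewhere. It vanishes
beyond $2R$. We apply to all the points the maps
$$y\mapsto y+t\,b(|y|)\frac y{|y|},\qquad0\le t\le1 .$$
Their gradients are symmetric, with eigenvalues at least $1-\delta/8$ in the clean annuli
and at least $1$ elsewhere. So the distance between two points can decrease only if the
segment joining them meets a clean annulus. This distance is then at least $1+\delta/4$, and
$(1-\delta/8)(1+\delta/4)>1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gibbs}]\mbox{}
\step{First}{Invariance under continuous motions.}
Let $H(z,\eta)$ be continuous on $(\R^2)^n\times\mathcal X$, together with $\nabla_zH$. We
assume that it has compact support in the open set where $z_1,\dots,z_n$ are at distances
larger than $1$ from each other and from $\eta$. Integration by parts produces no contact
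term, and gives
$$\Big|\E\sum_{z}\nabla_zH(z,\omega^N\setminus z)\Big|\le\frac{C_H}N\sum_i\int|\nabla_if^N|
\le C_H\sqrt{C_0/N},$$
where $z$ runs over the $n$-tuples of distinct points of $\omega^N$. Hence
$\E\sum_z\nabla_zH(z,\omega\setminus z)=0$. We disintegrate with respect to
$\eta=\omega\setminus z$ and use a countable family of functions $H$. The conditional
measure in the variable $z$ has zero gradient on the set without contact. Restricting to
$z\in B_R^n$ and $\eta\cap B_R=\emptyset$, we obtain, for every integer $R$:
\begin{itemize}
\item[$(*)$] given $\omega\setminus B_R$ and the number of points in $B_R$, these points
have a density which is constant on each connected component of the set of their positions
without contact.
\end{itemize}

\step{Second}{Invariance under jumps.}
We claim that the measure
$$\mathcal M(H):=\E\sum_{z\in\omega}\int_{\mathcal O(\omega\setminus z)}H(z,z',\omega\setminus z)\,dz'$$
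is symmetric in $(z,z')$. Let $\mathcal E_R$ be the symmetric set of triples $(z,z',\eta)$
for which a motion without contact inside $B_R$ brings $z$ to $z'$ and returns each point of
$\eta$ to its place. By $(*)$, the restriction of $\mathcal M$ to $\mathcal E_R$ is
symmetric. These sets increase with $R$, so it suffices to check that their union has full
measure. Take $r>\max(|z|,|z'|)+10$ and apply Lemma \ref{lem:unjam} to $\eta\cup\{z\}$. The
points in $B_{3r}$ are now at mutual distances larger than $3$. So $3z$ can travel to $3z'$
along a segment, with detours around the other points. We then reverse the motion associated
with $\eta\cup\{z'\}$. This proves the claim.

Let us also check that $\alpha>0$ almost surely. On the invariant event $\{\alpha=0\}$, the
open set $\mathcal O(\omega)$ is almost surely empty, by stationarity. This event is
determined by $\omega\setminus B_R$, so on it
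$\nu(\mathcal O\ne\emptyset\mid\omega\setminus B_R)=0$ for every $R$. But Lemma
\ref{lem:unjam} connects almost every $\omega$ to an open set of configurations with
$\mathcal O\ne\emptyset$. By $(*)$, this conditional probability is positive for some $R$.

\step{Third}{The Gibbs property.}
We argue as in the theory of canonical Gibbs measures \cite{Georgii}. Take
$H(z,z',\eta)=F(z,\eta)\,G(\eta)\,\chi_\ell(z')$, where $G$ is a bounded function of
$(\alpha,\varrho,\bar S)$, and $F$ is bounded, local and vanishes for large $z$. Using the
symmetry of $\mathcal M$ and letting $\ell\to\infty$, we get
$$\E\Big[G\alpha\sum_{z\in\omega}F(z,\omega\setminus z)\Big]
=\E\Big[G\varrho\int_{\mathcal O(\omega)}F(z,\omega)\,dz\Big].$$
So the conditional law of $\omega$ given $(\alpha,\varrho,\bar S)$, which is translation
invariant, satisfies
\begin{equation}\label{GNZ}
\E\sum_{z\in\omega}F(z,\omega\setminus z)=\zeta\,\E\int_{\mathcal O(\omega)}F(z,\omega)\,dz
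\end{equation}
with $\zeta:=\varrho/\alpha<\infty$. This identity characterizes the Gibbs measures of
activity $\zeta$ \cite{NZ}: given the points outside a bounded set, those inside form a
Poisson process of intensity $\zeta$ conditioned on the absence of overlap. Under the
conditional law, the mean density is $\varrho$ and the mean stress per unit area is $\bar S$.
If $\zeta=0$, the configuration is empty. Otherwise the proposition follows from the lemma
below.
\end{proof}

This lemma is a form of the virial theorem (compare \cite{Pre,Uch}). We prove it because we
need it for the whole tensor, and for every Gibbs state.

\begin{lem}
Let $\nu$ be a translation invariant law satisfying \eqref{GNZ} with $\zeta=e^\lambda$. Then
its mean density $\varrho$ belongs to $\partial p(\lambda)$, and its mean stress per unit
area $\bar S$ equals $p(\lambda)\Id$.
\end{lem}

\begin{proof}
Constants may depend on $\zeta$. Let $\Lambda$ be a large square and
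$Z_\Lambda(\zeta|\omega)$ the partition function with boundary condition
$\omega\setminus\Lambda$. The ratio $Z_\Lambda(e^{\lambda'}|\omega)/Z_\Lambda(e^\lambda|\omega)$
is the conditional expectation of $e^{(\lambda'-\lambda)\#(\omega\cap\Lambda)}$. Jensen's
inequality gives $p(\lambda')-p(\lambda)\ge\varrho(\lambda'-\lambda)$, which is the first
assertion.

\step{First}{A formula for $\bar S$.}
By \eqref{GNZ}, the $k$-point correlation function is at most $\zeta^k$. In particular
$c(y):=\nu(0,y\in\mathcal O(\omega))$ is Lipschitz. By \eqref{S} and \eqref{GNZ},
$$\bar S=\varrho\,\Id-\frac\zeta2\,\E\sum_{y\in\omega}\int_{\mathcal O(\omega)}
\chi(z)\dv_z(\theta_{zy}n_{zy})\,n_{zy}\otimes n_{zy}\,dz .$$
We integrate by parts as in Lemma \ref{lem:repl}. The term containing $\nabla\chi$ has mean
zero by stationarity. Applying \eqref{GNZ} to the boundary term, we find
\begin{equation}\label{virial}
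\bar S=\varrho\,\Id+\frac{\zeta^2}2\int_{|n|=1}c(n)\,n\otimes n\,dn .
\end{equation}

\step{Second}{Deformation of the disks.}
Let $B$ be a matrix of norm at most $1/2$, let $t>0$ be small and $L:=\Id+tB$. By a change of
variables, $Z_{L\Lambda}(\zeta)$ is the partition function in $\Lambda$ of the deformed model
with activity $\zeta\det L$ and constraint $|L(y-y')|>1$. The two constraints agree unless
$\big||y-y'|-1\big|\le t$.

Call a point of $\omega\cap\Lambda$ single if no other point of $\omega\cap\Lambda$ is within
distance $1+t$. The number $N_1$ of single points has mean $(\varrho+O(t))|\Lambda|$. Let
$\Gamma$ be the part of $\Lambda$ at distance more than $1+t$ from the single points and more
than $1$ from $\omega\setminus\Lambda$. Let $\Xi_{\Id}$ and $\Xi_L$ be the partition
functions, in the two models, of the configurations in $\Gamma$ without single point.
Integrating first over the points which are not single, we get
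\begin{equation}\label{ratio}
Z_{L\Lambda}(\zeta)\ge Z_\Lambda(\zeta|\omega)\;
\E\big[(\det L)^{N_1}\,\Xi_L/\Xi_{\Id}\ \big|\ \omega\setminus\Lambda\big].
\end{equation}
Put $W_L:=\frac{\zeta^2}2|\{(y,y')\in\Gamma^2,\ |y-y'|\le1+t,\ |L(y-y')|>1\}|=O(t|\Lambda|)$,
and define $W_{\Id}$ likewise. We claim that
\begin{equation}\label{dimers}
\log\Xi_{\Id}\le W_{\Id}+Ct^2|\Lambda|,\qquad\log\Xi_L\ge W_L-Ct^2|\Lambda| .
\end{equation}
For the first bound, we split a configuration into clusters connected at distance $1+t$ and
drop the constraints between clusters. Then $\log\Xi_{\Id}$ is at most the total weight of
one cluster. Pairs contribute $W_{\Id}$. By counting spanning trees, larger clusters
contribute at most $|\Lambda|\sum_{k\ge3}\zeta^kk^{k-2}(Ct)^{k-1}/k!$.

For the second bound, we keep only the configurations made of pairs at mutual distances
larger than $1+t$. Let $\Xi(\tau)$ be their partition function when the weight of a pair is
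multiplied by $\tau\in[0,1]$. Then $(\log\Xi)'(\tau)$ is the integral, against the weight of
a pair, of the probability that this pair can be added. The total weight is $(\det L)^2W_L$.
The probability is at least $1-Ct$, because the intensity of the pairs already present is
bounded by their weight. This proves \eqref{dimers}.

For $y,y'\in\Lambda$, the bounds on correlations give $\nu(y,y'\in\Gamma)=c(y-y')+O(t)$. For
$|n|=1$, the condition $|L(rn)|>1$ reads $r>1-tB[n]+O(t^2)$. Hence, for large $\Lambda$,
$$\frac{\E[W_L-W_{\Id}]}{|\Lambda|}=t\,\frac{\zeta^2}2\int_{|n|=1}c(n)B[n]\,dn+O(t^2).$$
We take logarithms in \eqref{ratio}, use Jensen's inequality and let $\Lambda$ grow. With
\eqref{virial},
$$(\det L-1)\,p(\lambda)\ge t\,\bar S:B-Ct^2 .$$
Thus $p(\lambda)\tr B\ge\bar S:B$. The same holds for $-B$, so $\bar S=p(\lambda)\Id$.
\end{proof}

\subsection{From the local density to the macroscopic one}

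\begin{proof}[Proof of Theorem \ref{thm:static}]
By Proposition \ref{prop:gibbs}, $\nu$ is locally absolutely continuous with respect to a
Poisson process. So the distances in $\omega$ are almost surely distinct, and different from
$1$ and $2$, and $S^\ell$ is continuous at $\nu$-almost every point. Thanks to the bound in
$L^{7/6}$, we can pass to the limit in the expectations below.

Let $H(y,x)$ be a matrix field and $\tilde H:=\gamma(\eps y)H$. The expectation of
$S^\ell(\omega^N):H(u/\eps,x)$ is that of $\frac1N\sum_iS_i:(\chi_\ell*\tilde H)(x_i,x)$.
Hence
\begin{equation}\label{avg}
\Big|\frac1N\E\sum_iS_i:\tilde H(x_i,x)-\E\big[S^\ell(\omega^N):H(u/\eps,x)\big]\Big|
\lesssim\ell\,\|\nabla_y\tilde H\|_\infty .
\end{equation}

\step{First}{$P(\varrho)=P(\rho(u))$ almost surely.}
As in \cite{Var}, we use a Green function. For $\ell\ge1$, $0<r<1$ and large $N$, let
$$k(y):=\frac y{2\pi|y|^2}\int_{B_{|y|}}(\chi_\ell-\chi_{r/\eps}),\qquad
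\mathbf k(y,x):=\sum_jk(y-x_j).$$
Then $k=\nabla\Delta^{-1}(\chi_\ell-\chi_{r/\eps})$ is supported in $\overline{B_{r/\eps}}$,
and $|\nabla^mk|\lesssim(\ell+|y|)^{-1-m}$ for $m\le2$. The centers being separated,
$$|\mathbf k|\lesssim r/\eps,\qquad|\nabla_y\mathbf k|\lesssim\log N,\qquad|\nabla_y^2\mathbf k|\lesssim1/\ell .$$
Put $H:=\nabla_y\mathbf k$. Its trace is bounded, has $L^1$ norm at most $2N$, and satisfies
$$\tr H(u/\eps,x)=\varrho^\ell(\omega^N)-\chi_r*\mu^N(u).$$
The Calder\'on--Zygmund inequality gives $\int|H|^8dy\lesssim N$, so
$\E|H(u/\eps,x)|^8\lesssim1$.

We apply Lemma \ref{lem:repl} to $v=\gamma(\eps y)\mathbf k$. Here $[v]\lesssim1/\ell+o(1)$
and $\nabla_yv=\tilde H+O(r)$, while $|\sum_i\int v(x_i,x)\cdot\nabla_if^N|\lesssim rN$ by
\eqref{H}. Using \eqref{avg} at the scale $\sqrt\ell$, we obtain
$$\limsup_{N\to\infty}\big|\E[S^{\sqrt\ell}(\omega^N):H(u/\eps,x)]\big|\lesssim r+\ell^{-1/2}.$$
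By Proposition \ref{prop:gibbs}, the trace-free part of $S^{\sqrt\ell}(\omega^N)$ tends to
zero in $L^{8/7}$ as $N\to\infty$ and then $\ell\to\infty$. So it does not contribute, and
$|\E[P(\varrho)(\varrho-\chi_r*\rho(u))]|\lesssim r$. Letting $r\to0$, we find
$$\E\big[P(\varrho)(\varrho-\rho(u))\big]=0 .$$
On the other hand $\varrho^\ell(\omega^N)=\chi_{\ell\eps}*\mu^N(u)$. Testing this identity
against products of bounded continuous functions of $\mu^N$ and of $u$, we get
$\E[\varrho\mid\rho,u]=\rho(u)$. In particular $\rho(u)<\rho_*$ almost surely, and
$$\E\big[P(\varrho)(\varrho-\rho(u))\mid\rho,u\big]
=\E\big[(P(\varrho)-P(\rho(u)))(\varrho-\rho(u))\mid\rho,u\big].$$
The last product is nonnegative, since $P$ is nondecreasing. It therefore vanishes almost
surely, which means that $P(\varrho)=P(\rho(u))$.

\step{Second}{Conclusion.}
Let $\Sigma$ be a smooth matrix field with compact support. We use \eqref{avg} with
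$\tilde H=\langle\mu^N,\psi\rangle\Sigma(\eps y)$, and let $N\to\infty$, then
$\ell\to\infty$. As $u$ is independent of $\rho$,
$$\frac1N\E\Big[\langle\mu^N,\psi\rangle\sum_iS_i:\Sigma(\eps x_i)\Big]\longrightarrow
\E\Big[\langle\rho,\psi\rangle P(\varrho)\frac{\tr\Sigma(u)}{\gamma(u)}\Big]
=\E\Big[\langle\rho,\psi\rangle\int P(\rho)\tr\Sigma\Big].$$
The left side is $O(\|\Sigma\|_\infty)$, whence $\E\int P(\rho)<\infty$. We finish by taking
$\Sigma=\nabla w$ and applying Lemma \ref{lem:repl} to
$v=\eps^{-1}\langle\mu^N,\psi\rangle w(\eps y)$, for which $[v]=O(\eps)$.
\end{proof}

\section{Convergence of the empirical measure}\label{sec:conv}

We return to \eqref{micro}, under (A1) and (A2), and use two classical facts for fixed $N$.
First, the equation has a unique strong solution, which depends continuously on the initial
point, because the Skorohod map of $Q_N$ is continuous \cite{ST,Saisho,BV}. Its reflection
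term is $\sum_jn_{ij}\,dL_{ij}$ for the disk $i$, with $L_{ij}=L_{ji}$ nondecreasing. So,
after an arbitrarily small perturbation and a random relabelling, we may assume that
$x(0)=q(0)/\eps$ has a symmetric density in $C^\infty_c(\Omega)$.

Second, reflected Brownian motion in a Lipschitz domain is the diffusion associated with the
Dirichlet form on $H^1$ (see \cite{FT}). Adding the bounded drift by Girsanov's theorem, one
finds that $x(t)$ has a symmetric density $f_t$, which is the variational solution of
\begin{equation}\label{FP}
\frac d{dt}\int f_t\Phi=\int_\Omega\big(\sqrt N f_t\,{\bf U}(\eps x)-\vartheta N\nabla f_t\big)\cdot\nabla\Phi .
\end{equation}
The weighted energy estimate gives $e^{|x|}f\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1(\Omega))$.
This justifies the choices $\Phi=|x|^2$ and, after replacing $f$ by $f+\eta$ with
$\eta\to0$, $\Phi=\log f$.

\begin{prop}\label{prop:apriori}
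Let $D_N(t):=\vartheta^2I(f_t)$. There is $C$, independent of $N$ and of
$\vartheta\in(0,1]$, such that
$$\sup_{t\le T}M_2(f_t)+\int_0^T\sqrt t\,D_N(t)\,dt\le C .$$
\end{prop}

\begin{proof}
We write $h$, $M_2$, $D$ for $h(f_t)$, $M_2(f_t)$, $D_N(t)$. From \eqref{FP},
$$\vartheta h'\le C-D/2,\qquad(\sqrt{M_2})'\le C+\sqrt D .$$
Let $\tau$ be the minimum of $1$ and of the first time when $\sqrt{M_2}$ has increased by
$1$. On $[0,\tau]$, Lemma \ref{lem:ent} gives $I(f_t)\ge ce^h-1$, hence
$(e^{-h})'\ge c\vartheta-Ce^{-h}/\vartheta$. So $e^{-h}\ge c\vartheta^2t$, whatever the
initial entropy, and $-C\le\vartheta h\le C\log(2/t)$. It follows that
$\int_{t/2}^tD\lesssim\log(2/t)$ for $t\le\tau$, and then $\int_0^\tau\sqrt t\,D\lesssim1$.
In particular $\int_0^\tau\sqrt D\lesssim\tau^{1/4}$, so $\tau$ is bounded from below. After
time $\tau$ we apply Gronwall's lemma, using
$(\vartheta h+2M_2)'\le C(1+M_2)-D/4$ and $M_2\le\vartheta h+2M_2+C$.
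\end{proof}

We will obtain at each time a random pair $(\rho,\Pi)$, with expectation $\E_t$ measurable in
$t$. Here $\rho\le\rho_*$ is a probability density, $\Pi\ge0$, and
\begin{equation}\label{bounds}
\sup_{t\le T}\E_t\int|y|^2\rho<\infty,\qquad\int_0^T\E_t\|\Pi\|_1\,dt<\infty .
\end{equation}
With $\mathcal A\varphi:=\int(\rho\,U\cdot\nabla\varphi+\Pi\Delta\varphi)$, it will satisfy
\begin{equation}\label{stat}
\Big[\E_\tau\langle\rho,\varphi\rangle\langle\rho,\psi\rangle\Big]_{\tau=s}^{\tau=t}
=\int_s^t\E_\tau\big[\langle\rho,\psi\rangle\mathcal A\varphi+\langle\rho,\varphi\rangle\mathcal A\psi\big]d\tau
\end{equation}
for $\varphi,\psi\in C_c^\infty(\R^2)\cup\{1\}$ and $0\le s<t\le T$. The next lemma is a
version of the usual $\dot H^{-1}$ stability estimate (see for example \cite{DDP}).

\begin{lem}\label{lem:uniq}
Assume \eqref{bounds} and \eqref{stat}, and that $(\rho,\Pi)$ takes its values almost
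everywhere in a fixed monotone subset of $\R^2$. If $\rho$ is deterministic at time $0$, then
it is deterministic at every time. In particular \eqref{macro} has at most one solution
satisfying \eqref{state}, and at most one satisfying \eqref{cong}.
\end{lem}

\begin{proof}
Let $\sigma:=\rho-\E_t\rho$ and $\varpi:=\Pi-\E_t\Pi$. By truncation, \eqref{stat} extends to
the functions $e^{\pm i\xi\cdot y}$. Subtracting the equation for the means, we get
$$\E_t|\hat\sigma(\xi)|^2=2\,\mathrm{Re}\int_0^t\E_\tau\Big[\overline{\hat\sigma(\xi)}
\big(-i\xi\cdot\widehat{\sigma U}(\xi)-|\xi|^2\hat\varpi(\xi)\big)\Big]d\tau .$$
We have $\E_t|\hat\sigma(\xi)|^2\lesssim|\xi|^2$ and $\|\sigma\|_2\lesssim1$. So
$X:=\nabla(-\Delta)^{-1}\sigma$ belongs to $H^1$, and $\E_t\|X\|_2^2$ is bounded. We multiply
by $|\xi|^{-2}e^{-\eta|\xi|^2}$, integrate and let $\eta\to0$. Since $e^{\eta\Delta}\sigma$
converges to $\sigma$ boundedly and almost everywhere,
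$$\E_t\|X\|_2^2=2\int_0^t\E_\tau\int(\sigma\,U\cdot X-\sigma\varpi)\,d\tau .$$
By monotonicity, the covariance $\E_\tau[\sigma\varpi]$ is nonnegative. Moreover
$$\int\sigma\,U\cdot X=\int\nabla U:\big(X\otimes X-\tfrac12|X|^2\Id\big)\lesssim\|X\|_2^2 .$$
Gronwall's lemma gives $\sigma=0$. For the last assertion, we choose one of two solutions with
probability $1/2$. Their densities agree, and the difference of their pressures is harmonic
and integrable, hence zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]\mbox{}
\step{First}{Convergence at fixed times.}
By Proposition \ref{prop:apriori}, the laws of $\mu^N_t$ are tight. If $\Phi$ is a polynomial
in finitely many $\langle\mu^N,\varphi\rangle$ with $\varphi\in C_c^\infty$, then \eqref{FP}
gives $|\frac d{dt}\E\Phi|\lesssim1+\sqrt{D_N}$, and $\int_s^t\sqrt{D_N}\lesssim(t-s)^{1/4}$.
So along a subsequence these laws converge for all $t$, and the limit is continuous in $t$.
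We denote its expectation by $\E_t$. By Thue's theorem it is carried by densities
$\rho\le\rho_*$. The first bound of \eqref{bounds} holds, and $\rho=\rho_0$ at time $0$.

Let $0<s<t$. As $I$ is convex, the densities $\frac1{t-s}\int_s^tf_\tau\,d\tau$ satisfy
\eqref{H}, and Theorem \ref{thm:static} applies to them. Put $\Pi:=\vartheta P(\rho)$. Taking
$\Phi=\langle\mu^N,\varphi\rangle\langle\mu^N,\psi\rangle$ in \eqref{FP}, we obtain
\eqref{stat} for $s>0$. The same theorem shows that $\int_s^t\E_\tau\|\Pi\|_1$ is finite and,
with the Cauchy--Schwarz inequality, that
\begin{equation}\label{dual}
\Big|\int_s^t\E_\tau\int\Pi\dv w\Big|^2\le\Big(\liminf_N\int_s^tD_N\Big)\int_s^t\E_\tau\int|w|^2\rho .
\end{equation}
With smooth truncations of $w(y)=y$, this gives
\begin{equation}\label{L1}
\Big(\int_s^t\E_\tau\|\Pi\|_1\,d\tau\Big)^2\lesssim(t-s)\liminf_N\int_s^tD_N .
\end{equation}
Summing over dyadic intervals, we get $\int_0^t\E_\tau\|\Pi\|_1\lesssim t^{1/4}$. So
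\eqref{bounds} holds, and \eqref{stat} extends to $s=0$. By Lemma \ref{lem:uniq}, the limit is
deterministic and is the unique solution $\rho^\vartheta$. Hence the whole sequence $\mu^N_t$
converges to $\rho^\vartheta_t$ in probability, for each $t$.

\step{Second}{Uniformity in time.}
Let $\varphi$ be smooth and convex, with bounded first and second derivatives. In It\^o's
formula for $\langle\mu^N_t,\varphi\rangle$, the reflection terms
$(\nabla\varphi(q_i)-\nabla\varphi(q_j))\cdot n_{ij}\,dL_{ij}$ are nonnegative. So
$\langle\mu^N_t,\varphi\rangle+Ct$ is the sum of a nondecreasing process and of a martingale
with variance $O(1/N)$. By the first step and the moment bound, it converges in probability at
each time, and its limit is continuous in $t$. By Dini's argument, the convergence is uniform
in $t$, in probability. Every function of $C_c^\infty$ is a difference of two such convex
functions, as one sees by adding a multiple of $\sqrt{1+|y|^2}$. The family
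$(\rho^\vartheta_t)_{t\le T}$ being tight, the theorem follows.
\end{proof}

\section{Application to the macroscopic model of crowd motion}\label{sec:crowd}

It remains to let the noise vanish. This is a stiff pressure limit of a standard kind (see
\cite{DDP} and its references), for which the previous section provides all the estimates.

\begin{proof}[Proof of Theorem \ref{thm:2}]
Uniformly in $\vartheta$, the second moments of $\rho^\vartheta_t$ are bounded and
$\int_0^t\|\Pi^\vartheta\|_1\lesssim t^{1/4}$. We apply \eqref{dual}, with
$\rho^\vartheta\le\rho_*$, and \eqref{L1} on the intervals of a partition of $[s,T]$. Summing
and refining the partition, we obtain
$$\int_s^T\big(\|\nabla\Pi^\vartheta\|_2^2+\|\Pi^\vartheta\|_1^2\big)\,dt
\lesssim\liminf_N\int_s^TD_N\lesssim s^{-1/2}.$$
By Nash's inequality, $\Pi^\vartheta$ is bounded in $L^2(s,T;H^1(\R^2))$ for every $s>0$. By
\eqref{macro}, the curves $t\mapsto\rho^\vartheta_t$ are equicontinuous for $d$. So along a
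subsequence, $\Pi^\vartheta$ converges weakly in these spaces to some $\Pi\ge0$, and
$\rho^\vartheta$ converges uniformly for $d$ to some $\rho$. The pair $(\rho,\Pi)$ is a
solution of \eqref{macro}.

The densities being bounded, they also converge in $C([0,T];H^{-1}_{loc})$. Hence
$\Pi^\vartheta(\rho_*-\rho^\vartheta)$ tends to $\Pi(\rho_*-\rho)$ in the sense of
distributions. For every $\eta\in(0,\rho_*)$,
$$0\le\Pi^\vartheta(\rho_*-\rho^\vartheta)\le\vartheta\rho_*P(\rho_*-\eta)+\eta\,\Pi^\vartheta .$$
Letting $\vartheta\to0$ and then $\eta\to0$, we get \eqref{cong}. By Lemma \ref{lem:uniq} the
limit is unique, so the whole family converges. We conclude with Theorem \ref{thm:1}.
\end{proof}

\begin{rem}
Since $\nabla\Pi=0$ almost everywhere on $\{\Pi=0\}$, the limit equation can be written
$\partial_t\rho+\dv\big(\rho\,(U-\nabla\Pi/\rho_*)\big)=0$, which is its form in
\cite{MRS,MRSV}. The saturation density is no longer a parameter of the model: it corresponds
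to the area fraction $\pi/\sqrt{12}$ of the triangular packing, whatever the initial
arrangement. By a diagonal argument, the convergence also holds for some sequence of noise
intensities $\vartheta_N\to0$. Our proof gives no rate for it.
\end{rem}

\begin{rem}
Two features of the model are essential to the proof. The absence of walls allows the dilation
behind \eqref{mass}; in a closed room, jammed configurations exist. The dimension enters in
Proposition \ref{prop:cluster}. For balls of $\R^n$, the same count of exponents replaces
$3/2$ by $(n+1)/(2n-2)$, which exceeds $1$ only for $n=2$. We do not know whether Theorem
\ref{thm:1} holds for hard spheres in dimension three.
\end{rem}

\end{document}
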